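\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\begin{document}
\title[Minimal hypersurfaces meeting all the others]
{Existence of minimal hypersurfaces meeting all the others in closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frankel proved that in positive Ricci curvature, a closed minimal hypersurface meets every other one and carries the fundamental group of the ambient manifold. We show that every closed Riemannian manifold of dimension between $3$ and $7$ contains infinitely many connected embedded minimal hypersurfaces with these two properties. No assumption is made on the metric. The proof adapts the method of cylindrical ends of A. Song.
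\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Frankel \cite{Fr} says that if a closed manifold $M$ has positive Ricci curvature, then each of its closed minimal hypersurfaces $\Gamma$ behaves like a hyperplane section of a projective variety: it meets every other closed minimal hypersurface, and $\pi_1(\Gamma)\to\pi_1(M)$ is onto. In dimension $3$ this is the starting point of Lawson's work on minimal Heegaard surfaces \cite{La}. Without the curvature assumption both conclusions fail for many minimal hypersurfaces, such as the cross section of a thin neck in a connected sum. One can still ask whether they hold for some.

\medskip
\noindent\textbf{Question.} \textit{Does every closed Riemannian manifold contain a connected closed embedded minimal hypersurface for which the two conclusions of Frankel's theorem hold?}
\medskip

We have not seen the question printed in this generality, but its topological half has long been studied in dimension $3$. Meeks \cite{Me} constructed minimal Heegaard surfaces in every flat $3$-torus. Following a program of Pitts and Rubinstein, Ketover, Liokumovich and Song \cite{KLS} produced one-sided or two-sided minimal Heegaard surfaces from strongly irreducible splittings. To our knowledge the question itself was open in each dimension, even for generic metrics.

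Min-max theory \cite{Pi,SS} provides many minimal hypersurfaces, but it says little about where their components lie. Marques and Neves \cite{MN} found infinitely many under the assumption that any two intersect. When $\Ric>0$, Glynn-Adey and Liokumovich \cite{GL} showed that at least $cL^n$ of them have area at most $L$, where $\dim M=n+1$. Song \cite{So} obtained infinitely many for every metric. He cuts $M$ along stable hypersurfaces and attaches cylindrical ends to one of the pieces, so his hypersurfaces are by construction disjoint from the stable ones along which he cuts. The connected hypersurfaces of large area found by Chodosh--Mantoulidis \cite{CM} and Li \cite{Li} for bumpy metrics, and by Stevens--Sun \cite{StS} for a much wider class of metrics, may also lie in a single piece. Generic density and equidistribution \cite{IMN,MNS} describe a whole sequence of hypersurfaces and not one of its members. The closest result on forcing an intersection is due to Montezuma \cite{Mo}, who found a minimal hypersurface meeting one given mean-concave domain.

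We answer the question for all metrics in the dimensions where min-max hypersurfaces are smooth.

\begin{theo}\label{main}
Let $(M^{n+1},g)$ be a connected closed Riemannian manifold with $3\le n+1\le7$. It contains infinitely many connected closed smoothly embedded minimal hypersurfaces $\Gamma$ such that
\begin{enumerate}
\item $\Gamma$ meets every closed immersed minimal hypersurface of $(M,g)$,
\item $\pi_1(\Gamma)\to\pi_1(M)$ is onto.
\end{enumerate}
More precisely, there is $c=c(M,g)>0$ such that for all large $L$, at least $cL^n$ of them have area at most $L$.
\end{theo}

In particular every closed minimal hypersurface, even a strictly stable one, is crossed by infinitely many others, and the union of all closed minimal hypersurfaces is connected. By (2), the preimage of $\Gamma$ in the universal cover is connected. Thus in these dimensions every $\mathbb Z^{n+1}$-periodic metric on $\mathbb R^{n+1}$ admits a connected properly embedded minimal hypersurface invariant under the whole lattice. The same holds for any torsion-free cocompact lattice acting on hyperbolic space.

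\subsection*{Outline of proof:}
The idea taken from \cite{So} is to place a cylinder along a stable hypersurface $\Sigma$. The maximum principle forces a minimal hypersurface which turns back inside the cylinder to be a slice. Slices have a linear cost, while the widths of a closed manifold grow sublinearly. In \cite{So} the cylinder is infinite and confines the min-max hypersurfaces. Here we do not cut $M$, and we make the cylinder arbitrarily short: a $C^1$-small change of metric creates a thin region foliated by minimal hypersurfaces next to $\Sigma$. We place many disjoint barriers in it, and we set up a min-max problem whose solutions must touch all of them. A solution does not have enough area to do this with slices, so it has to run through the cylinder.

We do this simultaneously along finitely many stable hypersurfaces, chosen by compactness so that a solution of area at most $L$ which passes them all is connected and meets every minimal hypersurface. There is no control on how many are needed. The main estimate is that all the barriers together nevertheless use up only $O(L^{1+n/3})$ parameters, out of the roughly $L^{n+1}$ available at area $L$. The counting argument of \cite{MN} applied to the remaining parameters ends the proof.

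Several other ingredients are borrowed. We use the Allen--Cahn min-max theory of \cite{Gu,GG}. Barriers are encoded by invariant cones of a gradient flow, as in the theory of sign-changing solutions \cite{BLW}. The main estimate counts alternating signs in the manner of Ky Fan \cite{Fan}, and relies on an iteration due to Bellettini \cite{Be}. We separate consecutive widths by perturbing the metric in a ball, as in \cite{IMN}.

\section{Min-max theory on a manifold with short cylinders}

Throughout, $(M,g)$ is as in Theorem \ref{main}. Unless it is called immersed, a minimal hypersurface is connected, closed and smoothly embedded. Its area is written $|\Sigma|$. The letters $c,C$ denote positive constants depending only on $(M,g)$. By the monotonicity formula, $|\Sigma|\ge c$.

\subsection{Preliminaries on minimal hypersurfaces and phase transitions}

A \emph{side} of a minimal hypersurface $\Sigma$ is a component $S$ of its unit normal bundle. So $\Sigma$ has either two sides isometric to it, or one side which is a double cover. The graph of $f:S\to\mathbb R$ is $\{\exp(f(v)v):v\in S\}$. If $f$ is small and positive, the graph is embedded, two-sided and disjoint from $\Sigma$. Let $H(f)$ be the divergence of its upward unit normal $\nu$, so that $H>0$ means that the mean curvature vector points down towards $\Sigma$. The linearization of $H$ at $0$ is $J=-\Delta-|A|^2-\Ric(\nu,\nu)$. We call $\Sigma$ \emph{stable} if $J\ge0$ on its sides.

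The first lemma is a variant of \cite[Lemma 11]{So}, which goes back to \cite{BBN}.

\begin{lemma}\label{fol}
Let $S$ be a side of a stable minimal hypersurface, and let $\chi\ge0$ be a smooth function on $S$, not identically zero. There are functions $f_s$ and numbers $\mu(s)$, smooth in $s$ near $0$, with
$$f_0=0,\qquad \partial_sf_s>0,\qquad H(f_s)=\mu(s)\chi .$$
Every solution of $H(f)=0$ which is small in $C^{2,\alpha}$ is one of the $f_s$.
\end{lemma}

\begin{proof}
If $J>0$, solve $H(f)=s\chi$ by the inverse function theorem. At $s=0$ we get $\partial_sf_s=J^{-1}\chi>0$. Otherwise $\ker J$ is spanned by a function $\phi>0$. Since $\int\chi\phi>0$, the map $(f,\mu)\mapsto(H(f)-\mu\chi,\int f\phi)$ has invertible differential at $(0,0)$. Let $(f_s,\mu(s))$ be the preimage of $(0,s)$. Then $\mu'(0)=0$, and $\partial_sf_s$ is a positive multiple of $\phi$ at $s=0$. In both cases the last assertion is the uniqueness part of the inverse function theorem.
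\end{proof}

Take $\chi\equiv1$. The graphs with $0\le s\le\tau$ foliate a \emph{collar} of the side $S$, and we write $\sigma$ for the parameter $s$ viewed as a function on this collar. The collar and the side are called \emph{contracting} if $\mu>0$ on $(0,\tau]$, and \emph{expanding} if $\mu<0$ on $(0,\tau]$.

If neither holds for any $\tau$, the side is \emph{accumulating}. In that case $\mu$ has arbitrarily small positive zeros, hence arbitrarily small positive zeros with $\mu'\ge0$. On the corresponding leaves the normal speed $w>0$ satisfies $Jw=\mu'\ge0$. So an accumulating side is a limit of stable minimal hypersurfaces disjoint from $\Sigma$.

If $\Sigma$ is not stable, the graphs of small positive multiples of a first eigenfunction have $H<0$. We use them as collars, and call the sides of $\Sigma$ expanding as well.

The next lemma is proved in the Appendix.

\begin{lemma}\label{disc}
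There is $c_0=c_0(M,g)>0$ with the following property. Let $L\ge1$ and $r=c_0L^{-1/3}$. Every stable minimal hypersurface $\Sigma$ with $|\Sigma|\le3L$ has a point $x$ such that $|A|\le2/r$ on $\Sigma\cap B(x,r/2)$.
\end{lemma}

For a smooth metric $h$, let $\mathcal M(h)=\mathcal M(h;L,p)$ be the set of non-zero varifolds $V=\sum m_i\Gamma_i$ of mass at most $L$, where the $m_i$ are positive integers and the $\Gamma_i$ are disjoint $h$-minimal hypersurfaces whose Morse indices add up to at most $p$. We call the $\Gamma_i$ the components of $V$, and we say that $V$ meets a set if $\spt V$ does. We need a small extension of Sharp's compactness theorem \cite{Sh}, which is the case $G=\varnothing$ below.

\begin{prop}\label{cpt}
Let $G$ be a finite union of stable minimal hypersurfaces for a smooth metric $h$. Let $h_i$ be smooth metrics which are bounded in $C^2$, converge to $h$ in $C^1$, and converge smoothly on compact subsets of $M\setminus G$. Then any sequence $V_i\in\mathcal M(h_i)$ has a subsequence converging as varifolds to some $V\in\mathcal M(h)$, and the supports converge in the Hausdorff distance.
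\end{prop}

\begin{proof}
The monotonicity formula holds uniformly in $i$. So a subsequence converges to a non-zero $h$-stationary varifold $V$, with Hausdorff convergence of the supports. By the index bound we may assume that there is a set $P$ of at most $p$ points such that every other point has a neighborhood in which $V_i$ is stable for large $i$.

In these neighborhoods the curvature of $V_i$ is locally bounded, by the usual blow-up argument. Indeed the minimal surface equation involves only first derivatives of the metric. These are uniformly Lipschitz, so $C^{2,\alpha}$ estimates hold uniformly. The rescaled metrics converge to a flat metric in $C^2$. A blow-up at points of large curvature would thus give a non-flat complete embedded stable minimal hypersurface of $\mathbb R^{n+1}$ with Euclidean volume growth, contradicting \cite{SS}. Hence on $M\setminus P$ the $V_i$ converge locally as $C^2$ graphs, with multiplicity, to a smooth embedded $h$-minimal hypersurface $\Gamma$, possibly disconnected.

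By unique continuation, a component of $\Gamma$ either coincides outside $P$ with one of the stable hypersurfaces forming $G$, or meets $G$ in a set of measure zero. Let $X$ be a vector field supported away from $P$ and from the components of the first kind. The second variation of $V_i$ along $X$ converges to that of $V$ by dominated convergence, because $\Ric_{h_i}$ is bounded and converges off $G$. Therefore $\Gamma$ has index at most $p$. In particular it is stable in a small punctured ball around each point of $P$, and it extends smoothly across $P$ by \cite{Wi}. Points have zero capacity, so the extension still has index at most $p$.
\end{proof}

Let $W(u)=(1-u^2)^2/4$ and $e_0=\int_{-1}^1\sqrt{2W}$. On $Y=\{u\in C^1(M):|u|<2\}$ consider the energy
$$E_{\epsilon,h}(u)=\frac1{e_0}\int_M\Big(\frac\epsilon2|\nabla u|_h^2+\frac{W(u)}\epsilon\Big)d\mathrm{vol}_h .$$
Its critical points solve $\epsilon^2\Delta_hu=W'(u)$ and satisfy $|u|\le1$. We will use two known facts.

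\medskip
\textbf{Fact 1} (\cite[Section 4]{GG}). There is $C_0=C_0(M,g)$ such that for each $p\ge1$ and all small $\epsilon$, there is an odd continuous map $\Phi:S^p\to Y$ with $E_{\epsilon,g}\circ\Phi\le C_0p^{1/(n+1)}$. The maps of \cite{GG} take values in $H^1(M)$. One truncates them at $\pm1$ and applies the heat semigroup for a short time.

\medskip
\textbf{Fact 2} (\cite{HT,TW,Gu,Ga}). Let $h$ be smooth and $\epsilon_i\to0$. Let $u_i$ be critical points of $E_{\epsilon_i,h}$ of Morse index at most $p$, whose energies converge to a number $\omega\in(0,L]$. After passing to a subsequence, there is $V\in\mathcal M(h)$ of mass $\omega$ such that $|u_i|\to1$ locally uniformly on $M\setminus\spt V$.

\medskip
Let $B\subset M$ be a connected open set with smooth boundary, whose mean curvature vector for $h$ is nowhere zero and points out of $B$. Choose a smooth function $w$ which is positive in $B$, negative outside $\overline B$, and equal to the signed distance near $\partial B$. The \emph{barrier} of $B$ is
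$$b_\epsilon=q(w/\epsilon)-\epsilon^{3/2},\qquad q(z)=\tanh(z/\sqrt2).$$
It converges to $1$ locally uniformly in $B$.

\begin{lemma}\label{barrier}
For small $\epsilon$ we have $\epsilon^2\Delta_hb_\epsilon>W'(b_\epsilon)$. If in Fact 2 the varifold $V$ does not meet $\overline B$, then for large $i$ either $u_i>b_{\epsilon_i}$ on $M$ or $u_i<-b_{\epsilon_i}$ on $M$.
\end{lemma}

\begin{proof}
Since $q''=W'(q)$,
$$\epsilon^2\Delta b_\epsilon-W'(b_\epsilon)=q''(|\nabla w|^2-1)+\epsilon q'\Delta w+\big[W'(q)-W'(q-\epsilon^{3/2})\big].$$
The bracket is at least $\epsilon^{3/2}$ where $|q|\ge0.9$, and at least $-\epsilon^{3/2}$ everywhere. In a fixed neighborhood of $\partial B$, the first term vanishes and $\Delta w$ has a positive lower bound. So there the second term is positive, and it is of order $\epsilon$ where $|q|\le0.9$. Outside this neighborhood $|q|\ge0.9$ and the first two terms are exponentially small. This proves the inequality.

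Suppose that $V$ misses $\overline B$. Up to changing the sign of $u_i$, we have $u_i\ge1/2$ on a fixed neighborhood of $\overline B$. There $v=1-u_i$ satisfies $\epsilon_i^2\Delta v\ge v/2$. Comparing $v$ on small balls with functions of the form $C_1\epsilon_i^2+C_2d(x,\cdot)^2$ gives $v=O(\epsilon_i^2)$ on a smaller neighborhood of $\overline B$. On that neighborhood $u_i>1-\epsilon_i^{3/2}>b_{\epsilon_i}$. Outside it, $b_{\epsilon_i}<-1\le u_i$.
\end{proof}

\subsection{Construction of the short cylinders}\label{constr}

For the rest of this section, fix a large number $L$ and set
\begin{equation}\label{defp}
p=\big\lfloor(L/2C_0)^{n+1}\big\rfloor .
\end{equation}

\begin{definition}
Let $\Sigma$ be a stable minimal hypersurface with $|\Sigma|\le3L$. A \emph{wall} with base $\Sigma$ is either $\Sigma$ itself (first kind), or the outer boundary $\{\sigma=\tau\}$ of a contracting collar of $\Sigma$ (second kind).
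\end{definition}

Fix a finite, possibly empty, family of walls. Let $\Sigma_1,\dots,\Sigma_l$ be their distinct bases, which may intersect each other. Choose balls $O_1,\dots,O_l$ with disjoint closures such that $O_\alpha$ meets $\Sigma_\alpha$ and $\overline{O_\alpha}$ misses the other bases. Fix an integer $m$ with $m|\Sigma_\alpha|>2L$ for all $\alpha$. Fix also a ball $D$ whose closure misses all the bases, and a smooth function $\psi:M\to[0,1]$ supported in $D$ and equal to $1$ on a smaller ball $D'$. The ball $D$ will serve in Section \ref{proof} to separate the widths.

We carry out the following construction on each side $S$ of each $\Sigma_\alpha$. Apply Lemma \ref{fol} with a function $\chi$ compactly supported over $\Sigma_\alpha\cap O_\alpha$. We obtain a second foliation near $\Sigma_\alpha$, and we view its parameter $s$ as a function on $R=\{0<s\le s_0\}$. Take $s_0$ so small that $R$ misses $D$, the other balls $O_\beta$, and the corresponding region on the other side of $\Sigma_\alpha$.

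Let $\varphi$ solve
$$n\,\partial_\nu\varphi=-H,\qquad\varphi=0\text{ on }\{s=0\}$$
along the curves orthogonal to the leaves, where $H=\mu(s)\chi$ is the mean curvature of the leaves. As $\mu(0)=0$, we have $\varphi=O(s^2)$ and $d\varphi=O(s)$. Let $\zeta:\mathbb R\to[0,1]$ be smooth, supported in $[1,4]$, equal to $1$ on $[2,3]$ and nonincreasing on $[3,4]$. For small $\rho>0$ put $\varphi_\rho=\zeta(s/\rho)\varphi$.

The function $\varphi_\rho$ is smooth on $M$ and supported in $R\cap O_\alpha$, so the functions associated with different sides have disjoint supports. Let $g_\rho$ be the product of $g$ with all the factors $e^{2\varphi_\rho}$. As $\rho\to0$, the metrics $g_\rho$ are bounded in $C^2$, converge to $g$ in $C^1$, and agree with $g$ outside shrinking neighborhoods of the bases. The mean curvature of a leaf of $R$ for $g_\rho$ is
\begin{equation}\label{newH}
e^{-\varphi_\rho}\Big((1-\zeta(s/\rho))H+\frac n\rho\,\zeta'(s/\rho)\,\varphi\,|\nabla s|\Big).
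\end{equation}
In particular all the leaves of the \emph{short cylinder} $\{2\rho\le s\le3\rho\}$ are minimal for $g_\rho$. Choose $m$ disjoint closed intervals of positive length in $(2\rho,3\rho)$. The corresponding unions of leaves are called \emph{bands}.

The next lemma expresses the linear cost of staying in a cylinder.

\begin{lemma}\label{reach}
There is $t_0\in(0,1/2)$ such that the following holds for $t\in[0,t_0]$ and all small $\rho$. If $V\in\mathcal M((1-t\psi)g_\rho)$ meets every band, then it meets every wall of the second kind in our family.
\end{lemma}

\begin{proof}
Let $\{\sigma=\tau\}$ be such a wall, on a side $S$ of $\Sigma_\alpha$. Decreasing $s_0$, we may assume that $R\subset\{0<\sigma<\tau\}$. At a maximum point of $\sigma$ on a leaf of $R$, this leaf touches from below a hypersurface with $H>0$. Hence $\mu(s)>0$ for $0<s\le s_0$, and so $\varphi\le0$ on $R$. By (\ref{newH}), the leaves with $2\rho\le s\le s_0$ have nonnegative mean curvature for $g_\rho$. The same holds for $(1-t\psi)g_\rho$, since $R$ misses $D$.

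Fix $\delta>0$ with $\{0<\sigma\le\delta\}\subset\{0<s<s_0\}$. If $t$ and $\rho$ are small, the level sets of $\sigma$ between $\delta$ and $\tau$ still have $H>0$ for $(1-t\psi)g_\rho$. Suppose that $V$ misses the wall. By the maximum principle it misses $\{\delta\le\sigma\le\tau\}$, and therefore it misses the leaf $\{s=s_0\}$.

Let $\Gamma$ be a component of $V$ meeting a band of $S$. The function $s$ attains its maximum on $\Gamma\cap R$ at a value in $(2\rho,s_0)$. By the strong maximum principle $\Gamma$ is a leaf, so it meets only one band of $S$. Thus $V$ contains $m$ distinct leaves, each of area at least $|\Sigma_\alpha|/2$ when $\rho$ is small. Its mass exceeds $L$, a contradiction.
\end{proof}

We now put a barrier in each band. Extend $\chi$ to a function $\hat\chi$ on $R$ which is constant along the curves orthogonal to the leaves. In the interior of each of the $m$ intervals choose $s_-<s_*<s_+$. Choose a smooth function $\theta$, supported in the union of the intervals, with $\theta'(s_-)>0>\theta'(s_+)$ for each of them. The function $\theta(s)\hat\chi$ is again supported in $R\cap O_\alpha$. For small $\kappa>0$, let $g_{\rho,\kappa}$ be the product of $g_\rho$ with all the factors $e^{2\kappa\theta(s)\hat\chi}$, and set
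$$h=h_{t,\rho,\kappa}=(1-t\psi)g_{\rho,\kappa},\qquad t\in[0,t_0].$$

For $h$, the mean curvature of a leaf in a band has the sign of $\theta'(s)\hat\chi$. So on each boundary component of $\{s_-<s<s_+\}$, the mean curvature vector points weakly outwards and is not identically zero. After a short time under the mean curvature flow, it points strictly outwards. We obtain a connected domain $B$ to which Lemma \ref{barrier} applies. Its closure lies in the band, and it contains the \emph{central leaf} $\{s=s_*\}$. Both $B$ and its barrier are chosen independently of $t$.

From now on the parameters are taken small in the order $\rho$, then $\kappa$, then $\epsilon$.

\subsection{Definition of the min-max widths and the cost of the barriers}

Write $E=E_{\epsilon,h}$. Let $b_1,\dots,b_I$ be the barriers of all the bands, and consider the open symmetric set
$$\mathcal N=\bigcup_{i=1}^I\{u\in Y:\ u>b_i\text{ on }M,\ \text{ or }\ u<-b_i\text{ on }M\}.$$
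The essential point in the next estimate is that $k$ does not depend on the family of walls.

\begin{prop}\label{cost}
There is an integer $k\le CL^{1+n/3}$, depending only on $(M,g)$ and $L$, such that for small $\rho,\kappa,\epsilon$ there is an odd continuous map $F:Y\to\mathbb R^k$ with no zero on $\mathcal N\cap\{E<L\}$.
\end{prop}

\begin{proof}
Fix finitely many charts onto $(-2,2)^{n+1}$, extending smoothly to the closure, such that the preimages of $(-1,1)^{n+1}$ cover $M$. Let $r$ be as in Lemma \ref{disc}. For each chart and each coordinate direction, divide the orthogonal face $(-2,2)^n$ into equal cubes $Q$ of side between $c_1r$ and $2c_1r$. Call each $Q\times(-2,2)$ a \emph{column}. There are at most $Cr^{-n}$ columns, and each point of $M$ lies in at most $C$ of them.

Near the point given by Lemma \ref{disc}, a base is a graph in the coordinate direction closest to its normal, over a disc of radius $cr$. So if $c_1=c_1(M,g)$ is small, each base contains a graph over a neighborhood of some $\overline Q$. For small $\rho$, each central leaf near this base then contains a graph over $Q$. Assign such a column and such a graph to each barrier. Number the barriers column by column, and inside each column by the height of the graph over the center of $Q$. Break ties arbitrarily.

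Define odd continuous functions on $Y$ by
$$y_i(u)=\big(\min_M(u-b_i)\big)^+-\big(\min_M(-u-b_i)\big)^+ .$$
For small $\epsilon$ we have $b_i>1/2$ on the $i$-th central leaf. So at most one of the two terms is non-zero, and $u\in\mathcal N$ exactly when some $y_i(u)\ne0$. If $\pm y_i(u)>0$, then $\pm u>1/2$ on the $i$-th graph.

Suppose that $E(u)<L$, and that $y_{i_1}(u),\dots,y_{i_d}(u)$ are non-zero with alternating signs, where $i_1<\dots<i_d$. Let $d_Q$ of these indices belong to the column over $Q$. They are consecutive in the list. Two successive graphs among them are disjoint, because $u$ has opposite signs on them. Since $Q$ is connected, these graphs are ordered over all of $Q$ as they are over its center. Hence along each vertical segment of the column, $u$ crosses $[-1/2,1/2]$ at least $d_Q-1$ times.

We have $\frac\epsilon2|\nabla u|^2+W(u)/\epsilon\ge\sqrt{2W(u)}\,|\nabla u|$ and $g/4\le h\le4g$. So the energy of $u$ in the column is at least $c(d_Q-1)r^n$. Summing over the columns gives
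$$d\le Cr^{-n}+CLr^{-n}\le CL^{1+n/3}.$$
Let $k$ be the integer part of the right-hand side, and set
$$F(u)=\sum_{i=1}^Iy_i(u)\,(1,i,\dots,i^{k-1}).$$
If $u\in\mathcal N$ and $E(u)<L$, the non-zero terms of the sequence $y_i(u)$ change sign at most $k-1$ times. So there is a polynomial $P$ of degree at most $k-1$ with $y_i(u)P(i)>0$ whenever $y_i(u)\neq0$. Then $\sum y_i(u)P(i)>0$, and therefore $F(u)\ne0$.
\end{proof}

The genus $\gamma(K)$ of a closed symmetric set $K\subset S^p$ is the least $d$ for which there is an odd continuous map $K\to\mathbb R^d\setminus\{0\}$. We have $\gamma(S^p)=p+1$. Intersecting $K$ with the zero set of an odd continuous function lowers the genus by at most one.

Let $k+2\le j\le p+1$ and $\lambda\in[2L/3,L]$. A pair $(\Phi,K)$ is \emph{admissible} if $\Phi:S^p\to\{E<\lambda\}$ is odd and continuous, and $K\subset S^p$ is closed and symmetric with $\gamma(K)\ge j$. Admissible pairs exist by Fact 1 and (\ref{defp}). Define
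$$\omega_j(\lambda,t;\rho,\kappa,\epsilon)=\inf\big\{a:\ \Phi(K)\subset\mathcal N\cup\{E<a\}\text{ for some admissible }(\Phi,K)\big\},$$
$$\omega_j(\lambda,t)=\limsup_{\rho\to0}\,\limsup_{\kappa\to0}\,\limsup_{\epsilon\to0}\ \omega_j(\lambda,t;\rho,\kappa,\epsilon).$$
These numbers are nonincreasing in $\lambda$.

Put $\ell(u)=\int_{D'}u\,d\mathrm{vol}_g$. There is $a_0>0$, depending only on $(D',g)$, such that for small $\epsilon$
\begin{equation}\label{iso}
u\in Y,\ \ell(u)=0\quad\Longrightarrow\quad\text{the energy of $u$ in $D'$ is at least }a_0.
\end{equation}
Indeed, if $\epsilon_i\to0$ and the energy of $u_i$ in $D'$ tends to $0$, then $W(u_i)\to0$ in $L^1(D')$ and the total variation of $\int_0^{u_i}\sqrt{2W}$ tends to $0$. So a subsequence of $u_i$ converges in $L^1(D')$ to $1$ or to $-1$.

If $(\Phi,K)$ were admissible with $\Phi(K)\subset\mathcal N\cup\{E<a_0\}$, then $(F,\ell)\circ\Phi$ would not vanish on $K$, and $\gamma(K)\le k+1$. Therefore
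\begin{equation}\label{range}
a_0\le\omega_j(\lambda,t;\rho,\kappa,\epsilon)\le L.
\end{equation}

\subsection{Min-max minimal hypersurfaces reaching the walls}

\begin{theo}\label{minmax}
Let $k+2\le j\le p+1$, $\lambda\in[2L/3,L]$ and $t\in[0,t_0]$. There is $V\in\mathcal M((1-t\psi)g)$ of mass $\omega_j(\lambda,t)$ which meets every wall of the family.
\end{theo}

\begin{proof}
In the first two steps we fix $\rho,\kappa,\epsilon$ and write $\omega=\omega_j(\lambda,t;\rho,\kappa,\epsilon)$. We show that $E$ has a critical point outside $\mathcal N$, of energy $\omega$ and of index at most $p$.

\medskip
\textbf{Step 1.} We set up a flow preserving $\mathcal N$. Let $\eta>0$, and take an admissible pair with $\Phi(K)\subset\mathcal N\cup\{E<\omega+\eta\}$. For $\beta\in C^1(M)$ close to $1$, let $E^\beta$ be the energy with $W$ replaced by $\beta W$.

For generic $\beta$, all non-constant solutions of $\epsilon^2\Delta u=\beta W'(u)$ are nondegenerate. This follows from the Sard--Smale theorem. Indeed an element of the kernel which is orthogonal to $\dot\beta W'(u)$ for all $\dot\beta$ vanishes on an open set, hence everywhere. The solutions $\pm1$ are nondegenerate, and the solution $0$ has energy larger than $2L$ since $\epsilon$ is small. By compactness, there are then finitely many solutions in $\{E\le L\}$.

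Choose such a $\beta$ so close to $1$ that $\|\beta-1\|_{C^1}<\min(\eta,1/2)$ and
\begin{itemize}
\item $\epsilon^2\Delta b_i>\beta W'(b_i)$ for all $i$,
\item $|E^\beta-E|<\eta$ on $\{E\le L\}$,
\item $\Phi(S^p)\subset\{E^\beta<\lambda'\}\subset\{E<\lambda\}$ for some number $\lambda'$.
\end{itemize}
Consider the smooth ordinary differential equation in $C^1(M)$
$$\dot u=T(u)-u,\qquad T(u)=(22-\epsilon^2\Delta)^{-1}\big(22u-\beta W'(u)\big).$$
The map $T$ is odd. On $\{|u|\le2\}$ it preserves the pointwise order, because $\beta W''\le22$ there. We have $T(b)>b$ when $b$ is one of the $b_i$ or the constant $-2$. If an orbit starting above $b$ touched $b$ for a first time, then $\dot u\ge T(b)-b>0$ at the contact point, which is impossible. So $Y$ and $\mathcal N$ are forward invariant.

The set $T(Y)$ is bounded in $C^{1,\alpha}$. By the variation of constants formula, the flow $\Psi_z$ exists on $Y$ for all times $z\ge0$ and has precompact orbits. Moreover
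$$\frac d{dz}E^\beta(u)=-\frac1{e_0\epsilon}\int_M\big(\epsilon^2|\nabla\dot u|^2+22\,\dot u^2\big).$$
Hence every orbit in $\{E^\beta<\lambda'\}$ converges to one of the finitely many solutions.

At a solution, the differential $DT$ is compact and symmetric for the scalar product $\int(\epsilon^2\nabla v\cdot\nabla v'+22vv')$. In this scalar product, $\mathrm{Id}-DT$ represents a positive multiple of the Hessian of $E^\beta$. So the solution is a hyperbolic rest point, and its local stable manifold has codimension equal to its Morse index.

\medskip
\textbf{Step 2.} Each $\Psi_z$ is a local diffeomorphism. So the points of $\{E^\beta<\lambda'\}$ whose orbits converge to solutions of index larger than $p$ lie in a countable union of submanifolds of codimension larger than $p$. Approximate $\Phi$ by a smooth odd map, and add $\sum_{i=0}^px_iv_i$ with small generic $v_i\in C^1(M)$. By parametric transversality the new map avoids these submanifolds. The conditions imposed on $\Phi$ are open, so they still hold.

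For every $z\ge0$ the pair $(\Psi_z\circ\Phi,K)$ is admissible. So there is $x_z\in K$ such that $\Psi_z(\Phi(x_z))$ lies outside $\mathcal N$ and has $E\ge\omega-\eta$. Up to time $z$, the orbit of $\Phi(x_z)$ is then outside $\mathcal N$ and has $E^\beta\ge\omega-2\eta$. Let $x$ be a limit point of $x_z$ as $z\to\infty$. The orbit of $\Phi(x)$ has these two properties for all times. Since $\Phi(x)\notin\mathcal N$, it starts with $E^\beta<\omega+2\eta$.

The limit of this orbit is a solution outside $\mathcal N$, of index at most $p$, with $|E^\beta-\omega|\le2\eta$. Let $\eta\to0$. By elliptic estimates a subsequence of these solutions converges in $C^2$. The limit is the desired critical point of $E$, because $\mathcal N$ is open and the index is lower semicontinuous.

\medskip
\textbf{Step 3.} We pass to the limit along sequences realizing the three upper limits. As $\epsilon\to0$, Fact 2 and (\ref{range}) give an element of $\mathcal M(h_{t,\rho,\kappa})$, which meets every band by Lemma \ref{barrier}. As $\kappa\to0$, Proposition \ref{cpt} gives an element of $\mathcal M((1-t\psi)g_\rho)$ which still meets every band. It meets the walls of the second kind by Lemma \ref{reach}, and it comes within distance $O(\rho)$ of every base. Finally let $\rho\to0$ and apply Proposition \ref{cpt} with $G=\bigcup\Sigma_\alpha$. The limit has mass $\omega_j(\lambda,t)$ and meets the walls of both kinds.
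\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $L$ be large and let $p$ be given by (\ref{defp}). Let $\mathcal F(L)$ be the set of minimal hypersurfaces of area at most $L$ which meet every minimal hypersurface and have only expanding sides. We first choose the walls.

\begin{lemma}\label{walls}
There is a finite family of walls such that any $V\in\mathcal M(g)$ meeting all of them is an integer multiple of a member of $\mathcal F(L)$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of $V\in\mathcal M(g)$ which are not such multiples. By Proposition \ref{cpt}, its closure is compact, and missing a given wall is an open condition. So it is enough to prove that every element of $\overline{\mathcal B}$ misses some wall.

\medskip
\textbf{Step 1.} We claim that for $V\in\mathcal B$ there is a stable minimal hypersurface $\Sigma$, with $|\Sigma|\le2L$, such that
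\begin{equation}\label{alt}
\Sigma\cap\spt V=\varnothing,\quad\text{or $\Sigma$ is a component of $V$ with a non-expanding side.}
\end{equation}
A hypersurface with a non-expanding side is stable. So we may assume that all sides of all components of $V$ are expanding. If $\spt V$ is disconnected, put $G=\spt V$. Otherwise $\spt V$ misses some minimal hypersurface, and we let $G$ be the union of the two.

Cut $M$ along $G$. As $M$ is connected, one of the resulting compact pieces $\Omega$ is adjacent to two different components of $G$. So $\partial\Omega$ is disconnected, and it has a component $S$ which is a side of a component of $V$. The class of $S$ in $H_n(\Omega;\mathbb Z_2)$ is non-zero. Minimize area in this class. By the regularity theory and the maximum principle, the minimizer is smooth and each of its components is either interior or a component of $\partial\Omega$. Its area is at most $|S|\le2L$.

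An interior component is part of the boundary of the region between the minimizer and $S$. Hence it is two-sided and stable, and we take it as $\Sigma$. A boundary component of the minimizer is not an expanding side, since the leaves of an expanding collar have smaller area. So it is a side of the component of $G$ which is not in $V$. This component is then stable, and we take it as $\Sigma$. The claim follows.

\medskip
\textbf{Step 2.} Let $V_i\in\mathcal B$ converge to $V$. If a component of $V$ has a contracting side, then $V$ misses the wall $\{\sigma=\tau\}$ for small $\tau$. If a component has an accumulating side, then $V$ misses a nearby stable leaf of area at most $3L$, which is a wall. So assume that all sides of the components of $V$ are expanding.

Let $\Sigma_i$ be given by Step 1 for $V_i$. By \cite{SS}, a subsequence converges smoothly, possibly with multiplicity, to a minimal hypersurface $\Sigma$ with $|\Sigma|\le2L$. The sides of $\Sigma_i$ cover those of $\Sigma$, so $\Sigma$ is stable. Apply Proposition \ref{cpt} to $V_i+\Sigma_i\in\mathcal M(g;3L,p)$. It shows that $\Sigma$ is either disjoint from $\spt V$ or a component of $V$. In the first case $V$ misses the wall $\Sigma$. We rule out the second.

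In that case the expanding collars of $\Sigma$ form a neighborhood $U$ of $\Sigma$. Any minimal hypersurface contained in $U$ meets $\Sigma$, since otherwise its lowest point would violate the maximum principle. For large $i$, $\Sigma_i$ lies in $U$. Let $S$ be a side of $\Sigma$. The preimage of $\Sigma_i$ under the normal exponential map of $S$ is an embedded multigraph, hence a union of single-valued minimal graphs, which are small in $C^{2,\alpha}$. By Lemma \ref{fol} each of these graphs is identically zero or nowhere zero. Since $\Sigma_i$ meets $\Sigma$, we conclude that $\Sigma_i=\Sigma$.

The sides of $\Sigma$ are expanding, so (\ref{alt}) says that $V_i$ misses $\Sigma$. On the other hand, by Hausdorff convergence $V_i$ has a component contained in $U$ for large $i$. This component meets $\Sigma$, a contradiction.
\end{proof}

\begin{lemma}\label{frankel}
Every $\Gamma\in\mathcal F(L)$ satisfies (1) and (2) of Theorem \ref{main}.
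\end{lemma}

\begin{proof}
Remove from $M$ a thin open neighborhood $U$ of $\Gamma$ bounded by leaves of the expanding collars. Each component $\Omega$ of $M\setminus U$ has strictly mean convex boundary and contains no embedded minimal hypersurface.

Let $\Omega_z$ be the level set flow of $\Omega$. By a theorem of White \cite[Theorem 11.1]{Wh}, in our dimensions the set $\bigcap_z\Omega_z$ is either empty or bounded by smooth closed embedded minimal hypersurfaces. So it is empty. The image of a closed immersed minimal hypersurface in $\Omega$ would be a static weak set flow, and would lie in every $\Omega_z$. Hence there is none. As $U$ can be taken arbitrarily thin, this proves (1).

Let $S$ be a component of $\partial\Omega$, and let $\hat\Omega$ be the cover of $\Omega$ associated with the image of $\pi_1(S)$. Then $S$ lifts to a compact boundary component $\hat S$. Suppose that $\partial\hat\Omega\neq\hat S$. Minimize perimeter among the subsets of $\hat\Omega$ which contain a fixed thin collar of $\hat S$ and avoid the corresponding collars of the other boundary components. The infimum is finite, and it is attained by local compactness. The mean convex leaves keep the boundary of the minimizer away from these collars, so this boundary is smooth and minimal. It is non-empty because $\hat\Omega$ is connected. It has finite area and $\hat\Omega$ has bounded geometry, so it is compact by the monotonicity formula. Its projection to $\Omega$ contradicts (1).

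Thus $\partial\hat\Omega=\hat S$. This means that $\partial\Omega=S$ and that $\pi_1(S)\to\pi_1(\Omega)$ is onto. By van Kampen's theorem, $\pi_1(\overline U)\cong\pi_1(\Gamma)$ surjects onto $\pi_1(M)$.
\end{proof}

It remains to prove that $\#\mathcal F(L)\ge cL^n$. We may assume that $\mathcal F(L)$ is finite. Then so is
$$\mathcal A=\{d|\Gamma|:\ \Gamma\in\mathcal F(L),\ d\in\{1,2,\dots\},\ d|\Gamma|\le L\}.$$
Apply Section 2 to the walls of Lemma \ref{walls}, with a ball $D$ whose closure misses both the bases and the members of $\mathcal F(L)$.

For all small $t\ge0$, any $V\in\mathcal M((1-t\psi)g)$ which meets all the walls has its mass in $\mathcal A$. To see this, consider such varifolds $V_i$ with $t_i\to0$. By Proposition \ref{cpt} and Lemma \ref{walls}, a subsequence converges to a multiple of a member of $\mathcal F(L)$. So along this subsequence $V_i$ eventually misses $\overline D$. It then belongs to $\mathcal M(g)$, and Lemma \ref{walls} applies to it. Together with Theorem \ref{minmax}, this gives
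\begin{equation}\label{values}
\omega_j(\lambda,t)\in\mathcal A\quad\text{for } k+2\le j\le p+1,\ \lambda\in[2L/3,L]\text{ and small }t\ge0.
\end{equation}

Each function $\lambda\mapsto\omega_j(\lambda,0)$ is monotone and takes finitely many values. So there are $\lambda_1<\lambda_2$ such that all these functions are constant on $[\lambda_1,\lambda_2]$. Call their values $\omega_j$. We claim that
\begin{equation}\label{strict}
\omega_j<\omega_{j+1}\qquad\text{for }k+2\le j\le p.
\end{equation}
Write $E_t$ for the energy of the metric $h_{t,\rho,\kappa}$. The conformal factor multiplies the two terms of the energy density by $(1-t\psi)^{(n-1)/2}$ and $(1-t\psi)^{(n+1)/2}$. Using (\ref{iso}), we get
$$(1-t)^nE_0\le E_t\le E_0,\qquad E_t(u)\le E_0(u)-a_0t/2\quad\text{if }\ell(u)=0.$$
Recall that $\mathcal N$ does not depend on $t$. Let $t>0$ be so small that $\lambda_1\le(1-t)^n\lambda_2$. A pair which is admissible for $(j,\lambda_1,t)$ is then admissible for $(j,\lambda_2,0)$. If $(\Phi,K)$ is admissible for $(j+1,\lambda_1,0)$, then $(\Phi,K\cap\{\ell\circ\Phi=0\})$ is admissible for $(j,\lambda_1,t)$. Comparing the levels and taking upper limits, we obtain
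$$(1-t)^n\omega_j\le\omega_j(\lambda_1,t)\le\omega_{j+1}-a_0t/2.$$
If $\omega_{j+1}\le\omega_j$, then by (\ref{values}) the finite set $\mathcal A$ meets $[(1-t)^n\omega_j,\omega_j)$ for all small $t>0$. This is impossible, and (\ref{strict}) is proved.

Hence $\mathcal A$ has at least $p-k$ elements. By (\ref{defp}) and Proposition \ref{cost}, for large $L$,
\begin{equation}\label{count}
\sum_{\Gamma\in\mathcal F(L)}\Big\lfloor\frac L{|\Gamma|}\Big\rfloor\ \ge\ \big\lfloor(L/2C_0)^{n+1}\big\rfloor-CL^{1+n/3}\ \ge\ cL^{n+1}.
\end{equation}
Each term on the left is at most $CL$, so $\#\mathcal F(L)\ge cL^n$. By Lemma \ref{frankel}, Theorem \ref{main} follows. \qed

\begin{remark}
The left-hand side of (\ref{count}) equals $\sum_{d\ge1}\#\mathcal F(L/d)$. If $\#\mathcal F(L)$ were $o(L^{n+1})$, this sum would be $o(L^{n+1})$ by dominated convergence. So along a sequence of values of $L$ tending to infinity, the exponent $n$ in Theorem \ref{main} can be replaced by $n+1$.
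\end{remark}

\section*{Appendix}

We prove Lemma \ref{disc}. The iteration below is the one used by Bellettini \cite{Be} in Euclidean space. We write it out because we need it in a Riemannian manifold, with constants independent of the area.

\begin{proof}[Proof of Lemma \ref{disc}]
Integrals are taken over a side $S$ of $\Sigma$, so $|S|\le6L$. Put $a=|A|$. We use the stability inequality, and Simons' inequality in the refined form of \cite[Section 1]{SSY}:
$$\int a^2f^2\le\int|\nabla f|^2+C\int f^2,\qquad a\Delta a+a^4\ge\frac1n|\nabla a|^2-C(1+a^2)\quad\text{on }\{a>0\}.$$
Let $\xi>0$ and $v=(a-\xi)^+$, and let $\eta$ be a Lipschitz cutoff function. Take $f=v\eta$ in the first inequality, and write $\int|\nabla f|^2=\int v^2|\nabla\eta|^2-\int v\eta^2\Delta a$. Multiply the second inequality by $v\eta^2/a$ and integrate. Since $va^3-v^2a^2=\xi va^2$, we get
\begin{equation}\label{cacc}
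\frac1n\int\frac va|\nabla a|^2\eta^2\le\int v^2|\nabla\eta|^2+\xi\int va^2\eta^2+C\int_{\{a>\xi\}}(1+a^2)\eta^2 .
\end{equation}

Stability with $f=1$ gives $\int a^2\le CL$. Taking $\eta=1$ and $\xi\to0$ in (\ref{cacc}) gives $\int|\nabla a|^2\le CL$. Stability with $f=a$ then gives $\int a^4\le CL$. Hence $\int a^3\le CL$.

Take a maximal family of disjoint balls of radius $r$ centered on $\Sigma$. The doubled balls cover $\Sigma$. By the monotonicity formula each of them contains area at most $Cr^n|\Sigma|$. So there are at least $cr^{-n}$ balls, and one of them, $B(x,r)$, satisfies $\int_{B(x,r)}a^3\le CLr^n$. Rescale the metric so that this ball has radius $1$. Inequality (\ref{cacc}) holds with the same constant, and now
$$\int_{B(x,1)}a^3\le CLr^3=Cc_0^3 .$$

Let $f\ge0$ be Lipschitz with $|\{f>0\}|\le1$. Since $n/(n-1)\ge6/5$, the Michael--Simon inequality \cite{MS} applied to $f^{5/2}$ gives
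$$\|f\|_3^{5/2}\le C\int f^{3/2}(|\nabla f|+f),\qquad\text{hence}\qquad\|f\|_3^2\le C\int(|\nabla f|^2+f^2).$$
Set
$$\xi_j=2-2^{-j},\qquad B_j=B(x,\tfrac12+2^{-j-1}),\qquad X_j=\int_{B_j\cap\{a>\xi_j\}}a^3 .$$
Let $\eta$ be supported in $B_j$ and equal to $1$ on $B_{j+1}$, with $0\le\eta\le1$ and $|\nabla\eta|\le C2^j$. Put $\xi'=(\xi_j+\xi_{j+1})/2$ and $f=(a-\xi')^+\eta$. If $c_0$ is small, then $|\{f>0\}|\le X_0\le1$.

On $\{a>\xi'\}$ we have $(a-\xi_j)/a\ge2^{-j-3}$. So (\ref{cacc}) with $\xi=\xi_j$ gives $\int(|\nabla f|^2+f^2)\le C8^jX_j$. On $B_{j+1}\cap\{a>\xi_{j+1}\}$ we have $a\le2^{j+3}f$. Therefore
$$X_{j+1}\le C8^j\|f\|_3^3\le C^{j+1}X_j^{3/2}.$$
As $X_0\le Cc_0^3$, this forces $X_j\to0$ when $c_0$ is small enough. Thus $a\le2$ on $B(x,1/2)$, which is the conclusion of the lemma after scaling back.
\end{proof}

\end{document}
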